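\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\operatorname{e}}
\newcommand{\MM}{\mathcal M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Short exponential sums with multiplicative coefficients]{Sharp estimates for exponential sums with multiplicative coefficients in almost all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be multiplicative with $|f|\le1$, let $1\le H\le X$, and let $D$ be the least value of $q(1+H|\alpha-a/q|)$ over all fractions $a/q$. We prove
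\[
 \bigg(\frac1X\int_X^{2X}\bigg|\sum_{x<n\le x+H}f(n)\e(n\alpha)\bigg|^2dx\bigg)^{1/2}
 \ll_\eps\frac H{\log X}+\frac H{\sqrt D}+H^{3/4+\eps}.
\]
For $H\ge(\log X)^{4+\eps}$ and every $\alpha$, the first two terms give the exact order of the supremum over $f$. For every $H$, however small, we show that the inequality of Montgomery and Vaughan holds in almost all intervals of length $H$, with first term $H/\log X$. The minor arc method of Matom\"aki, Radziwi\l\l\ and Tao saves at most a factor $\log H$; here the saving reaches $H^{1/4-\eps}$, and the exponent $1/4$ is optimal. The proof rests on a bilinear estimate in which both variables may be much longer than the interval.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Previous literature and new results}

Put $\e(t)=\exp(2\pi it)$, and let $\MM$ be the set of multiplicative functions with $|f(n)|\le1$ for all $n$. Daboussi's theorem \cite{DD} says that $f(n)\e(n\alpha)$ has mean value zero when $f\in\MM$ and $\alpha$ is irrational. Its standard quantitative form is due to Montgomery and Vaughan \cite[Corollary~1]{MV}: when $(a,q)=1$, $|\alpha-a/q|\le q^{-2}$ and $2\le R\le q\le N/R$,
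\begin{equation}\label{eq:MV}
 \sum_{n\le N}f(n)\e(n\alpha)\ll\frac N{\log N}+\frac N{\sqrt R}(\log R)^{3/2}.
\end{equation}
Bachman \cite{Bachman} lowered the last factor to $\sqrt{\log R\log\log R}$, and Robles \cite{R1} lowered it to $\sqrt{\log\log 3R}$. The folklore conjecture that no such factor is needed (see \cite{dBG,GL}) was then proved by Robles \cite{R2} and, for $|\alpha-a/q|\le1/(qN)$ with the best constant, by Gou \cite{Gou}. This settles the order of magnitude for long sums.

Applications to binary problems, such as \cite{MRT,Tao}, need cancellation in almost all \emph{short} intervals. The relevant quantity is
\begin{equation}\label{eq:V}
 V_f(X,H,\alpha)=\bigg(\frac1X\int_X^{2X}\bigg|\sum_{x<n\le x+H}f(n)\e(n\alpha)\bigg|^2dx\bigg)^{1/2},
\end{equation}
which is trivially $O(H)$. Matom\"aki, Radziwi\l\l\ and Tao \cite[Section~3]{MRT} obtained cancellation on the minor arcs by extracting from $n$ a prime factor smaller than $H$. The integers with no such factor have density $\gg1/\log H$ and must be discarded, so that method cannot go below $H/\log H$. This barrier is pointed out in \cite{MRT}. Menon \cite{Menon} has essentially reached it for the Liouville function, and discusses it in his introduction.

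We determine the true size of \eqref{eq:V}, uniformly over $\MM$. It is governed by
\begin{equation}\label{eq:D}
 D(\alpha,H)=\min_{q\in\N}\big(q+H\|q\alpha\|\big)
 =\min_{a/q}\,q\Big(1+H\Big|\alpha-\frac aq\Big|\Big),
\end{equation}
where $\|t\|$ is the distance from $t$ to $\Z$. Dirichlet's approximation theorem gives
\begin{equation}\label{eq:D-range}
 1\le D(\alpha,H)\le2\sqrt H\qquad(H\ge1).
\end{equation}

\begin{theorem}\label{thm:main}
Let $f\in\MM$, $X\ge3$, $1\le H\le X$ and $\alpha\in\R$, and put $D=D(\alpha,H)$. Then
\begin{equation}\label{eq:main-log}
 V_f(X,H,\alpha)\ll\frac H{\log X}+\frac H{\sqrt D}(\log 2D)^{3/2},
\end{equation}
and for every $\eps>0$
\begin{equation}\label{eq:main-sharp}
 V_f(X,H,\alpha)\ll_\eps\frac H{\log X}+\frac H{\sqrt D}+H^{3/4+\eps}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:order}
For all $X,H,\alpha$ as in Theorem~\ref{thm:main},
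\begin{equation}\label{eq:lower}
 \sup_{f\in\MM}V_f(X,H,\alpha)\gg\frac H{\log X}+\frac H{\sqrt D}.
\end{equation}
If $H\ge(\log X)^{4+\eps}$, or if $D\le H^{1/2-\eps}$, then
\begin{equation}\label{eq:order}
 \sup_{f\in\MM}V_f(X,H,\alpha)\asymp_\eps\frac H{\log X}+\frac H{\sqrt D}.
\end{equation}
\end{theorem}

Under the hypotheses of \eqref{eq:MV} the upper bounds read as follows.

\begin{corollary}\label{cor:R}
Let $f\in\MM$, $H\le X$, $(a,q)=1$, $|\alpha-a/q|\le q^{-2}$ and $2\le R\le q\le H/R$. Then
\[
 V_f(X,H,\alpha)\ll\frac H{\log X}+\frac H{\sqrt R}(\log R)^{3/2}.
\]
If also $H\ge(\log X)^{4+\eps}$ or $R\le H^{1/2-\eps}$, then
\[
 V_f(X,H,\alpha)\ll_\eps\frac H{\log X}+\frac H{\sqrt R}.
\]
\end{corollary}

All constants are effective, and $f$ may depend on $X$, $H$ and $\alpha$. By Chebyshev's inequality, the short sum is at most $KV_f(X,H,\alpha)$ outside a set of $x\in[X,2X]$ of measure at most $X/K^2$. Corollary~\ref{cor:binary} applies the method to the correlations of $f$ with an arbitrary sequence.

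\subsection{Comparison with earlier bounds}

Take $\alpha=\sqrt2$, so that $D\asymp\sqrt H$. For $H\le(\log X)^4$ the two theorems give
\[
 H^{3/4}\ll\sup_{f\in\MM}V_f(X,H,\sqrt2)\ll H^{3/4}(\log2H)^{3/2},
\]
and for $(\log X)^{4+\eps}\le H\le X$ the supremum is $\asymp_\eps H/\log X$. So the barrier $H/\log H$ is passed by a power of $H$ in the first range. In the second, intervals of polylogarithmic length already show the full saving available for the long sum.

The results carry no information when $D$ is bounded. There cancellation depends on $f$, and it is the subject of the Matom\"aki-Radziwi\l\l\ theorem \cite{MR,MR2}. Theorems on two-point correlations \cite{Tao,OpenAI} say more than Theorem~\ref{thm:main} when $H$ is fixed and $f$ is nonpretentious, but they are not uniform over $H$ and $\MM$. None of these results is used below.

\begin{remark}
The folklore bound at a rational point follows from Theorem~\ref{thm:main}. Let $(a,q)=1$, $q\le(\log N)^3$ and $H=\sqrt N$, so that $D(a/q,H)=q$ for large $N$. The sum of $f(n)\e(an/q)$ over $X<n\le2X$ has modulus at most $(X/H)V_f(X,H,a/q)+O(H)$. Summing \eqref{eq:main-sharp} over $X=N/2^k\ge H$ gives $\sum_{n\le N}f(n)\e(an/q)\ll N/\log N+N/\sqrt q$. This includes the range $q=(\log N)^{2+o(1)}$ that was open before \cite{Gou,R2}.
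\end{remark}

\subsection{Overview of the proof}

By Plancherel's theorem it suffices to bound the mean square of a long exponential sum over an arc of length $2/H$. For a bilinear sum, we separate the variables by a Mellin transform, much as in \cite[Section~5]{MRT2}. We then use the oscillation of $\e(\alpha mn)$ at each Mellin frequency, and keep the two resulting factors under one integral. That integral has a positive kernel. It is therefore bounded by a count of solutions of $mn-m'n'=h$, which an upper-bound sieve estimates to the right order. Neither variable has to be shorter than $H$.

We can thus extract from $n$ a prime factor as large as $X^{1/10}$, using Ramar\'e's identity as in \cite{MR,Gou}. The integers that remain are treated with prime-pair sieve bounds, following Montgomery and Vaughan \cite{MV}; they give the term $H/\log X$. To obtain $q$ rather than $\varphi(q)$, we split off the part of $n$ composed of primes dividing $q$ and evaluate the Gauss sums that arise. That device is used for long sums in \cite{Gou,R2}, together with the pretentious large sieve, which is not needed here.

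\subsection{Notation}

Throughout, $L=\log X$, the letters $p,\ell$ denote primes, and \emph{dyadic} means of the form $2^k$ with $k\ge0$. We write $d\mid q^\infty$ if all primes dividing $d$ divide $q$, and $*$ for Dirichlet convolution. Implied constants depend only on the parameters shown as subscripts.

Fix a smooth $w:\R\to[0,1]$, supported in $[1/2,4]$ and equal to $1$ on $[1,3]$. For an arithmetic function $c$ put
\begin{equation}\label{eq:I}
 F_c(\theta)=\sum_nc(n)w(n/X)\e(n\theta),\qquad
 I(c)=I_H(c)=\bigg(\frac1X\int_{\alpha-1/H}^{\alpha+1/H}|F_c(\theta)|^2d\theta\bigg)^{1/2}.
\end{equation}
Then $I$ is a seminorm, and Parseval's identity gives
\begin{equation}\label{eq:trivial}
 I(c)^2\le\frac2X\sum_{n\le4X}|c(n)|^2.
\end{equation}
Except in Corollary~\ref{cor:R} and its proof, $a/q$ is from now on a fraction attaining the minimum in \eqref{eq:D}. It is necessarily reduced. We set
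\begin{equation}\label{eq:parameters}
 \beta=\alpha-\frac aq,\qquad B=1+H|\beta|,\qquad D=qB,\qquad T=\frac{BX}H\ge B.
\end{equation}

\subsection{Organization of the paper}

Section~\ref{sec:inputs} contains the sieve bounds and the facts about Gauss sums. The bilinear estimate is proved in Section~\ref{sec:bilinear} and applied to dyadic blocks in Section~\ref{sec:blocks}. The upper bounds are assembled in Section~\ref{sec:proof}, and the lower bounds are proved in Section~\ref{sec:sharpness}. Section~\ref{sec:conclusion} describes what remains open.

\section{Preliminaries and imported estimates}\label{sec:inputs}

We import two sieve estimates. The first is \cite[Theorem~2.2]{HR} for an interval, and the second is \cite[Theorem~2]{MVls}.

\begin{proposition}[Upper-bound sieve]\label{prop:sieve}
Let $Z\ge2$. For each prime $\ell\le Z$ choose $\varrho(\ell)\le2$ residue classes modulo $\ell$. Among at most $Z$ consecutive integers, the number lying in none of the chosen classes is
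\[
 \ll Z\exp\Big(-\sum_{\ell\le Z}\frac{\varrho(\ell)}\ell\Big).
\]
\end{proposition}

\begin{proposition}[Brun-Titchmarsh]\label{prop:BT}
If $(b,q)=1$ and $y>q$, an interval of length $y$ contains $\ll y/(\varphi(q)\log(y/q))$ primes $p\equiv b\pmod q$.
\end{proposition}

We also use Mertens' estimates and the bound $\sum_{j\le x}(j/\varphi(j))^2\ll x$. By partial summation the latter gives, for every $x>0$,
\begin{equation}\label{eq:phi}
 \sum_{j\ge1}\frac j{\varphi(j)}\exp(-j/x)\ll x,\qquad
 \sum_{j\ge1}\frac{(j/\varphi(j))^2}{1+j^2/x^2}\ll x.
\end{equation}
For a character $\chi$ modulo $q$ let $\tau(\chi,d)=\sum_{r\bmod q}\chi(r)\e(dr/q)$.

\begin{lemma}\label{lem:gauss}
For $1/2<\sigma\le1$ and every $\chi$ modulo $q$,
\[
 \sum_{d\mid q^\infty}\frac{|\tau(\chi,d)|}{d^\sigma}\ll_\sigma\sqrt q.
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the sum is the product over $p^k\Vert q$ of the local sums $\sum_{j\ge0}p^{-j\sigma}|\tau(\chi_p,p^j)|$, where $\chi_p$ is the component of $\chi$ modulo $p^k$. We use the evaluation in \cite[Theorem~9.12]{MVbook}.

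If $\chi_p$ has conductor $p^b>1$, the only nonzero term has $j=k-b$, and then $|\tau(\chi_p,p^j)|=p^{(k+j)/2}$. The local sum is thus at most $p^{k/2}$. If $\chi_p$ is principal, then $|\tau(\chi_p,p^j)|$ is $0$ for $j<k-1$, is $p^{k-1}$ for $j=k-1$, and is at most $p^k$ for $j\ge k$. The local sum is then at most $5p^{k(1-\sigma)}$. This is at most $5p^{k/2}$, and it exceeds $p^{k/2}$ for only $O_\sigma(1)$ prime powers $p^k$.
\end{proof}

Let $\lambda,u,v$ be arithmetic functions bounded by $1$ in modulus. We say that $(\lambda,u,v)$ is of the \emph{first kind} if $\lambda=\ind_{\{1\}}$, so that $\lambda*u*v=u*v$. It is of the \emph{second kind} if $\lambda$ is supported on integers $d\mid q^\infty$, while $u$ and $v$ are supported on integers coprime to $q$. Given $\sigma$, put
\[
 E_u(t)=\sum_{r\bmod q}\bigg|\sum_{m\equiv r\ (q)}\frac{u(m)}{m^{\sigma+it}}\bigg|^2.
\]

\begin{lemma}\label{lem:pointwise}
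Let $1/2<\sigma\le1$, let $(\lambda,u,v)$ be finitely supported and of either kind, and put $c=\lambda*u*v$. Then for all real $t$
\begin{equation}\label{eq:pointwise}
 \bigg|\sum_n\frac{c(n)\e(an/q)}{n^{\sigma+it}}\bigg|^2\ll_\sigma qE_u(t)E_v(t).
\end{equation}
\end{lemma}

\begin{proof}
For the first kind, this holds because the matrix $(q^{-1/2}\e(ars/q))_{r,s\bmod q}$ is unitary. For the second kind, insert
\[
 \e(admn/q)=\frac1{\varphi(q)}\sum_{\chi\bmod q}\chi(amn)\tau(\overline\chi,d)\qquad((mn,q)=1).
\]
By Lemma~\ref{lem:gauss}, the sum in \eqref{eq:pointwise} is
\[
 \ll_\sigma\frac{\sqrt q}{\varphi(q)}\sum_{\chi\bmod q}
 \bigg|\sum_m\frac{u(m)\chi(m)}{m^{\sigma+it}}\bigg|\,
 \bigg|\sum_n\frac{v(n)\chi(n)}{n^{\sigma+it}}\bigg|.
\]
Cauchy-Schwarz and orthogonality of characters bound this by $(qE_u(t)E_v(t))^{1/2}$.
\end{proof}

\section{A bilinear estimate on a short arc}\label{sec:bilinear}

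\subsection{Reduction to a counting problem}

\begin{proposition}\label{prop:bilinear}
Under the hypotheses of Lemma~\ref{lem:pointwise}, suppose that $u$ is supported in $[M,2M]$. Then
\begin{equation}\label{eq:bilinear}
 I(c)^2\ll_\sigma qTX^{2\sigma-2}
 \sum_{\substack{m\equiv m'\ (q)\\ n\equiv n'\ (q)}}
 \frac{|u(m)u(m')v(n)v(n')|}{(mm'nn')^\sigma}
 \exp\Big(-B\Big|\log\frac m{m'}\Big|-T\Big|\log\frac{mn}{m'n'}\Big|\Big).
\end{equation}
\end{proposition}

\begin{proof}
By complex conjugation we may assume $\beta\ge0$. Put $W(y)=y^\sigma w(y)$ and
\[
 k(\xi,t)=\int_0^\infty W(y)y^{it}\e(\xi y)\frac{dy}y,\qquad
 \psi(t)=X^{it}\sum_n\frac{c(n)\e(an/q)}{n^{\sigma+it}}.
\]
Mellin inversion gives $F_c(a/q+\xi/X)=(2\pi)^{-1}X^\sigma\int_\R\psi(t)k(\xi,t)\,dt$. The arc in \eqref{eq:I} corresponds to $\xi\in\Xi=[T-2T/B,T]\subseteq[-T,T]$. Hence
\[
 I(c)^2\ll X^{2\sigma-2}\mathcal J,\qquad
 \mathcal J=\int_\Xi\bigg|\int_\R\psi(t)k(\xi,t)\,dt\bigg|^2d\xi.
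\]
For $U>0$ let $\kappa_U(t)=(1+t^2/U^2)^{-1}$, and recall that
\begin{equation}\label{eq:poisson}
 \int_\R\kappa_U(t)x^{it}\,dt=\pi U\exp(-U|\log x|)\qquad(x>0).
\end{equation}
The phase of $k(\xi,t)$ is $\phi(y)=t\log y+2\pi\xi y$, with $1/2\le y\le4$. If $|\xi|\le T$ and $|t|>100T$, then $|\phi'|\gg|t|$ and $\phi'',\phi'''\ll|t|$. Two integrations by parts give
\begin{equation}\label{eq:k-tail}
 k(\xi,t)\ll t^{-2}\qquad(|\xi|\le T,\ |t|>100T).
\end{equation}

\emph{The case $B\le4$.} Let $\psi_0$ be the restriction of $\psi$ to $|t|\le100T$. As a function of $\xi$, the integral $\int\psi_0(t)k(\xi,t)\,dt$ is a Fourier transform of $y^{-1}W(y)\int\psi_0(t)y^{it}\,dt$. By two applications of Plancherel's theorem, its squared $L^2$ norm is $\ll\int|\psi_0|^2$. For the remaining $t$, Cauchy-Schwarz and \eqref{eq:k-tail} give
\[
 \bigg|\int_{|t|>100T}\psi(t)k(\xi,t)\,dt\bigg|^2\ll\frac1T\int_{|t|>100T}|\psi(t)|^2\frac{dt}{t^2}.
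\]
Since $\Xi$ has length at most $2T$ and $T\ge1$, Lemma~\ref{lem:pointwise} yields
\[
 \mathcal J\ll\int_\R|\psi(t)|^2\kappa_T(t)\,dt\ll_\sigma q\int_\R E_u(t)E_v(t)\kappa_T(t)\,dt.
\]
Expand the squares and apply \eqref{eq:poisson}. This proves \eqref{eq:bilinear}, because $\exp(-B|\log(m/m')|)\ge1/16$ in this case.

\emph{The case $B>4$.} Now $\Xi\subseteq[T/2,T]$. Let $T/2\le\xi\le T$. If $|t|\le T$, then $\phi'$ is monotone and at least $(\pi-2)T$. If $|t|>T$, then $|\phi''|\ge T/16$. The first and second derivative tests therefore give $k(\xi,t)\ll T^{-1/2}$. Together with \eqref{eq:k-tail} this shows that
\begin{equation}\label{eq:k-bound}
 |k(\xi,t)|^2\ll T^{-1}\kappa_T(t).
\end{equation}
The bounds \eqref{eq:k-tail} and \eqref{eq:k-bound} also hold for the kernel $k_1$ formed with $yW'(y)$ in place of $W(y)$. Differentiating $\xi^{it}k(\xi,t)=\int_0^\infty W(y/\xi)y^{it}\e(y)\,dy/y$ with respect to $\xi$, we find
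\[
 k(\xi,t)=\xi^{-it}\bigg(T^{it}k(T,t)+\int_\xi^T\zeta^{it}k_1(\zeta,t)\frac{d\zeta}\zeta\bigg).
\]
Insert this into $\mathcal J$, take absolute values after integrating in $t$, and extend the range of $\zeta$ to $[T/2,T]$. By Minkowski's inequality it suffices to bound
\[
 \mathcal J_1=\int_\Xi\bigg|\int_\R\psi_1(t)\xi^{-it}\,dt\bigg|^2d\xi
\]
uniformly for integrable $\psi_1$ with $|\psi_1|^2\ll_\sigma(q/T)E_uE_v\kappa_T$.

Write $\xi=T\exp(-s)$, so that $0\le s\le4/B$ on $\Xi$. Majorize the indicator of this range by $\exp(4-B|s|)$, open the square, and integrate over $s\in\R$. This gives
\[
 \mathcal J_1\ll\frac TB\iint|\psi_1(t)\psi_1(t')|\,\kappa_B(t-t')\,dt\,dt'.
\]
By the inequality of arithmetic and geometric means,
\[
 T|\psi_1(t)\psi_1(t')|\ll_\sigma q\big(E_u(t')E_v(t)\kappa_T(t)+E_u(t)E_v(t')\kappa_T(t')\big).
\]
The two terms contribute equally, so
\[
 \mathcal J_1\ll_\sigma\frac qB\iint E_u(t+s)E_v(t)\kappa_B(s)\kappa_T(t)\,ds\,dt.
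\]
Expanding the squares and applying \eqref{eq:poisson} in each variable proves \eqref{eq:bilinear}.
\end{proof}

\subsection{The mechanism: why long variables are allowed}

This subsection is explanatory. Take $\alpha=a/q$, $m\asymp M$ and $n\asymp X/M$. The proof leads to the integral of $E_u(t)E_v(t)$ over $|t|\ll X/H$. One could bound $E_u$ pointwise and apply a mean value theorem to $E_v$; the Type~II estimate of \cite{MRT2} proceeds in this manner. That leaves a term $M/H$ in $I(c)^2$, and so requires $M<H$.

We instead expand the product and use positivity, as in the majorant principle \cite[Chapter~7]{Mont}. The quadruples counted satisfy $|mn-m'n'|\ll H$ and \emph{two} congruences modulo $q$. One expects about $X+XH/q^2$ of them, whether or not $M<H$. Each has weight $q/(HX)$, which gives $q/H+1/q$.

\section{Estimates for dyadic blocks}\label{sec:blocks}

In this section $X$ is large.

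\begin{proposition}\label{prop:count}
Let $\max\{2,q\}\le z\le y\le X^{1/10}$ and $1\le M,\Delta\le X^{1/10}$, and put $\rho=\log z/\log y$. Let $\mathcal A\subseteq[M,2M]$ be a set of integers, each with at most one prime factor exceeding $z$. Let $(\lambda,u,v)$ be of either kind, with $\lambda$ supported in $[\Delta,2\Delta)$, $u$ supported on $\mathcal A$, and $v$ supported on integers with no prime factor in $(z,y]$. Put $\eta=1$ for the first kind and $\eta=\varphi(q)/q$ for the second. Then for $1/2<\sigma\le1$
\begin{equation}\label{eq:count}
 I(\lambda*u*v)^2\ll_\sigma\frac DH\Delta^{2\sigma-1}\rho\,\mathcal G+\Delta^{2\sigma-2}\eta\rho^2\mathcal Q,
\end{equation}
where
\[
 \mathcal G=\frac1{M^2}\sum_{m,m'\in\mathcal A}(m,m'),\qquad
 \mathcal Q=\frac1{M^2}\sum_{\substack{m,m'\in\mathcal A\\ m\equiv m'\ (q)}}(m,q)\exp\Big(-\frac{B|m-m'|}{2M}\Big).
\]
\end{proposition}

\begin{proof}
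Put $N=X/(8M\Delta)$. In view of the support of $w$, we may restrict $v$ to $[N,32N]$ without changing $I(\lambda*u*v)$. We then apply Proposition~\ref{prop:bilinear}.

Fix $m,m'\in\mathcal A$ with $m\equiv m'\pmod q$, and let $g=(m,m')$. For the pairs $(n,n')$ in \eqref{eq:bilinear}, the integer $h=mn-m'n'$ is divisible by both $q$ and $g$. Since $(g,q)=(m,q)$, we may write
\[
 h=\frac{qg}{(m,q)}\,j\qquad(j\in\Z).
\]
For given $h$, the pairs have the form
\[
 (n,n')=(n_0+km'/g,\ n_0'+km/g),
\]
where $k$ lies among at most $Z=32Ng/M$ consecutive integers. Note that $Z\ge X^{7/10}\ge y$.

We sieve the variable $k$. As $m/g$ and $m'/g$ are coprime, the condition $\ell\nmid nn'$ excludes at least one class of $k$ modulo $\ell$. It excludes two classes if $\ell\nmid mm'h$, since a common divisor of $n$ and $n'$ divides $h$. This condition holds for $z<\ell\le y$, and for the second kind it also holds for $\ell\mid q$. By Proposition~\ref{prop:sieve}, there are $\ll Z\rho$ pairs with $h=0$. For $h\ne0$ the number of pairs is
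\[
 \ll Z\eta\rho^2\exp\bigg(\sum_{\ell>z,\ \ell\mid mm'h}\frac1\ell\bigg)
 \ll Z\eta\rho^2\frac{|j|}{\varphi(|j|)},
\]
because all but at most two of the primes in the sum divide $j$.

We have $|\log(mn/m'n')|\ge|h|/(64MN)$. Summing over $j$ by \eqref{eq:phi}, we obtain
\[
 \sum_{n\equiv n'\ (q)}|v(n)v(n')|\exp\Big(-T\Big|\log\frac{mn}{m'n'}\Big|\Big)
 \ll\frac{Ng}M\rho+\frac{N^2(m,q)}{qT}\eta\rho^2.
\]
Also $|\log(m/m')|\ge|m-m'|/(2M)$. Hence \eqref{eq:bilinear} gives
\[
 I(\lambda*u*v)^2\ll_\sigma qTX^{2\sigma-2}(MN)^{-2\sigma}
 \Big(MN\rho\,\mathcal G+\frac{(MN)^2}{qT}\eta\rho^2\mathcal Q\Big).
\]
This is \eqref{eq:count}, since $MN=X/(8\Delta)$ and $qT/X=D/H$.
\end{proof}

\begin{lemma}\label{lem:GQ}
If $\mathcal A$ is the set of primes in $(M,2M]$ and $M\ge\max\{2,D^2\}$, then
\begin{equation}\label{eq:GQ-prime}
 \mathcal G\ll\frac1{\log M},\qquad\mathcal Q\ll\frac1{\varphi(q)B(\log M)^2}.
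\end{equation}
If $\mathcal A\subseteq[M,2M]$ is arbitrary and $M\ge\max\{1,D/9\}$, then
\begin{equation}\label{eq:GQ-all}
 \mathcal G\ll\log2M,\qquad\mathcal Q\ll D^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For primes, the bound for $\mathcal G$ follows from Chebyshev's estimate. Each prime $m>M$ is coprime to $q$, and $M/(Bq)\ge\sqrt M$. By Proposition~\ref{prop:BT}, an interval of length $M/B$ therefore contains $\ll M/(\varphi(q)B\log M)$ primes $m'\equiv m\pmod q$. The weight in $\mathcal Q$ decays geometrically along such intervals on either side of $m$, and \eqref{eq:GQ-prime} follows.

In general, $\sum_{m,m'\le2M}(m,m')\le\sum_{g\le2M}g(2M/g)^2\ll M^2\log2M$. For fixed $m$, the exponential weights in $\mathcal Q$ have sum $\ll1+M/D\ll M/D$. Finally $\sum_{m\le2M}(m,q)\le2M\sum_{d\mid q}1\ll M\sqrt D$.
\end{proof}

Factors shorter than $D$ need a different argument. It uses the minimality in \eqref{eq:D}.

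\begin{lemma}\label{lem:short}
Let $M\le\min\{D/9,X^{1/10}\}$ be dyadic. Let $u,v$ be bounded by $1$, with $u$ supported in $[M,2M)$ and $v$ supported on integers with no prime factor up to $X^{1/20}$. Then
\[
 I(u*v)^2\ll\frac M{HL}+\frac1{\sqrt M\,L^2}.
\]
\end{lemma}

\begin{proof}
Put $Z=4X/M$ and restrict $v$ to $n\le Z$. By Mellin inversion, $w(mn/X)$ is an integral of $(mn/X)^{it}$ against a fixed integrable function of $t$. By Minkowski's inequality it is enough to bound
\[
 \Sigma=\frac1X\int_{\alpha-1/H}^{\alpha+1/H}\bigg(\sum_{M\le m<2M}|S(m\theta)|\bigg)^2d\theta,
 \qquad S(\theta)=\sum_{n\le Z}v(n)n^{it}\e(n\theta),
\]
uniformly in $t$. Put $\delta=4M/H$. Since $9M\le D\le1+H/2$, we have $\delta\le1/4$. Cauchy-Schwarz and a change of variable give
\[
 \Sigma\le\frac1X\sum_{M\le m<2M}\int_{m\alpha-\delta/2}^{m\alpha+\delta/2}|S(\theta)|^2d\theta
 \le\frac2X\int_0^1\Phi(\theta)|S(\theta)|^2d\theta,
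\]
where
\[
 \Phi(\theta)=\sum_{M\le m<2M}\max\Big\{0,1-\frac{\|\theta-m\alpha\|}\delta\Big\}.
\]
For $1\le k<M$, the definition of $D$ gives $H\|k\alpha\|\ge D-k>8M$, that is, $\|k\alpha\|>2\delta$. The summands of $\Phi$ thus have disjoint supports. Its Fourier coefficients satisfy
\[
 \widehat\Phi(0)=M\delta,\qquad
 \sum_{h\in\Z}(1+\delta^2h^2)|\widehat\Phi(h)|^2\le\int_0^1\big(\Phi^2+\delta^2\Phi'^2\big)\ll M\delta.
\]
Cauchy-Schwarz and \eqref{eq:phi} now show that
\[
 \sum_{h\ne0}|\widehat\Phi(h)|\frac{|h|}{\varphi(|h|)}\ll(M\delta)^{1/2}\delta^{-1/2}=\sqrt M.
\]
By Proposition~\ref{prop:sieve}, the $h$th Fourier coefficient of $|S|^2$ is $\ll Z/L$ for $h=0$, and is $\ll ZL^{-2}|h|/\varphi(|h|)$ otherwise. Therefore $\Sigma\ll(Z/X)(M\delta/L+\sqrt M/L^2)$, as required.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{The mean square on an arc}

\begin{proposition}\label{prop:arc}
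Under the hypotheses of Theorem~\ref{thm:main},
\begin{align}
 I_H(f)&\ll L^{-1}+D^{-1/2}(\log2D)^{3/2},\label{eq:arc-log}\\
 I_H(f)&\ll_\eps L^{-1}+D^{-1/2}+H^{-1/4+\eps}.\label{eq:arc-sharp}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:trivial} we may assume that $D$ is large, and then $X$ is large by \eqref{eq:D-range}. We may also assume $D\le L^3$. Indeed, $D(\alpha,H')$ is continuous in $H'$ and $D(\alpha,1)\le3/2$. If $D>L^3$, there is thus an $H'\in[1,H]$ with $D(\alpha,H')=L^3$, and \eqref{eq:arc-log} for $H'$ gives $I_H(f)\le I_{H'}(f)\ll1/L$. We shall use several times that
\begin{equation}\label{eq:DH}
 \sqrt{D/H}\ll H^{-1/4}\ll D^{-1/2}.
\end{equation}

\emph{The decomposition.} Let $z$ be the dyadic number in $[D^2,2D^2)$, and put $y_j=z^{2^j}$. Let $J\ge0$ be the largest index with
\[
 y_J\le\min\{\exp(D^2),X^{1/10}\},
\]
so that $J\ll\log D$. Let $\mathcal B_j$ be the set of integers with no prime factor in $(z,y_j]$, and let $\omega_j(n)$ be the number of distinct prime factors of $n$ in $(y_j,y_{j+1}]$. Let $u_P$ be the restriction of $f$ to the primes in $(P,2P]$, and define
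\[
 v_j(n)=\frac{f(n)\ind_{\mathcal B_j}(n)}{1+\omega_j(n)},\qquad
 f_1=\sum_{0\le j<J}\ \sum_{\substack{y_j\le P<y_{j+1}\\ P\text{ dyadic}}}u_P*v_j,\qquad
 f_2=f\ind_{\mathcal B_J}.
\]
The function $f_1$ vanishes on $\mathcal B_J$. Every other $n$ lies in exactly one set $\mathcal B_j\setminus\mathcal B_{j+1}$ with $j<J$. Only that $j$ contributes to $f_1(n)$, and
\[
 f_1(n)=\sum_{\substack{p\mid n\\ y_j<p\le y_{j+1}}}\frac{f(p)f(n/p)}{1+\omega_j(n/p)}.
\]
There are $\omega_j(n)$ terms, and each denominator is at least $\omega_j(n)$. Hence $|f_1|\le1$. Moreover $f(n)=f_1(n)+f_2(n)$ unless $p^2\mid n$ for some $p>z$. By \eqref{eq:trivial},
\begin{equation}\label{eq:split}
 I(f)\le I(f_1)+I(f_2)+O(1/D).
\end{equation}

\emph{First estimate for $f_1$.} Apply Proposition~\ref{prop:count} to $u_P*v_j$, as a triple of the first kind, with $M=P$, $y=y_j$ and $\Delta=\sigma=1$. Here $\rho\le2\log z/\log P$. By \eqref{eq:GQ-prime},
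\begin{equation}\label{eq:block-one}
 I(u_P*v_j)\ll\sqrt{\frac DH}\,\frac{\sqrt{\log z}}{\log P}+\frac1{\sqrt{\varphi(q)B}}\,\frac{\log z}{(\log P)^2}.
\end{equation}
For sums over dyadic $P$ with $z\le P<y_J$ we have
\begin{equation}\label{eq:P-sums}
 \sum_P\frac1{\log P}\ll J\ll\log D,\qquad\sum_P\frac{\log z}{(\log P)^2}\ll1.
\end{equation}
Using \eqref{eq:DH} and $q/\varphi(q)\ll\log D$, we conclude that
\begin{equation}\label{eq:f1-log}
 I(f_1)\ll D^{-1/2}(\log D)^{3/2}.
\end{equation}

\emph{Second estimate for $f_1$.} Let $0<\eps\le1/4$. All primes dividing $q$ are at most $z$. Hence $v_j=\lambda*v_j'$, where $\lambda$ is the restriction of $f$ to $d\mid q^\infty$, and $v_j'$ is the restriction of $v_j$ to integers coprime to $q$.

Taken together, the terms with $d\ge z^2$ form the restriction of $f_1$ to the integers whose largest divisor $d\mid q^\infty$ is at least $z^2$. The number of such integers up to $4X$ is at most
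\[
 4X\sum_{\substack{d\mid q^\infty\\ d\ge z^2}}\frac1d
 \le\frac{4X}z\prod_{p\mid q}(1-p^{-1/2})^{-1}\ll\frac{Xq}z\le\frac XD.
\]
By \eqref{eq:trivial} they contribute $O(D^{-1/2})$ to $I(f_1)$.

For dyadic $\Delta<z^2$, let $\lambda_\Delta$ be the restriction of $\lambda$ to $[\Delta,2\Delta)$. The triple $(\lambda_\Delta,u_P,v_j')$ is of the second kind, and $\Delta\le4L^{12}\le X^{1/10}$. Apply Proposition~\ref{prop:count} with $\sigma=1/2+\eps/4$. The factor $\eta=\varphi(q)/q$ cancels the totient in \eqref{eq:GQ-prime}, and we get
\[
 I(\lambda_\Delta*u_P*v_j')\ll_\eps
 \Delta^{\eps/4}\sqrt{\frac DH}\,\frac{\sqrt{\log z}}{\log P}
 +\frac{\Delta^{-1/4}}{\sqrt D}\,\frac{\log z}{(\log P)^2}.
\]
Sum over $\Delta$ and $P$. By \eqref{eq:P-sums}, \eqref{eq:DH} and $z\le8H$,
\begin{equation}\label{eq:f1-sharp}
 I(f_1)\ll_\eps z^{\eps/2}\sqrt{D/H}\,(\log D)^{3/2}+D^{-1/2}\ll_\eps H^{-1/4+\eps}+D^{-1/2}.
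\end{equation}

\emph{The estimate for $f_2$.} In view of \eqref{eq:split}, \eqref{eq:f1-log} and \eqref{eq:f1-sharp}, it remains to prove
\begin{equation}\label{eq:f2}
 I(f_2)\ll L^{-1}+D^{-1/2}.
\end{equation}
Suppose first that $\exp(D^2)\le X^{1/10}$. Then $\log y_J>D^2/2$. By Proposition~\ref{prop:sieve}, the set $\mathcal B_J$ has $\ll XD^{-2}\log z\ll X/D$ elements up to $4X$, and \eqref{eq:trivial} suffices.

Otherwise $y_J>X^{1/20}$. Write $f_2=u*v$, where $u$ is the restriction of $f$ to integers with all prime factors at most $z$, and $v$ is its restriction to integers with no prime factor up to $y_J$. For dyadic $M$, let $u^{(M)}$ be the restriction of $u$ to $[M,2M)$. Put $M_1=\exp((\log z)^2)$, which is at most $X^{1/10}$ because $z\le2L^6$. We divide the blocks into three ranges.

By Lemma~\ref{lem:short}, the blocks with $M\le D/9$ contribute
\[
 \ll\sum_M\Big(\sqrt{\frac M{HL}}+\frac1{M^{1/4}L}\Big)\ll\sqrt{\frac DH}+\frac1L.
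\]

For $D/9<M\le M_1$, apply Proposition~\ref{prop:count} for the first kind with $y=y_J$, so that $\rho\ll(\log D)/L$. By \eqref{eq:GQ-all},
\[
 I(u^{(M)}*v)\ll\sqrt{\frac DH}\,\frac{(\log D)^{3/2}}{\sqrt L}+\frac{\log D}{D^{1/4}L}.
\]
There are $O((\log D)^2)$ such blocks, and $\log D\le3\log L$. Their total is again $\ll\sqrt{D/H}+1/L$.

The blocks with $M>M_1$ add up to a restriction of $f_2$ to integers with a divisor $m>M_1$ free of primes exceeding $z$. By Rankin's trick, the number of such integers up to $4X$ is at most
\[
 4XM_1^{-1/\log z}\prod_{p\le z}\big(1-p^{-1+1/\log z}\big)^{-1}\ll\frac{X\log z}z\ll\frac XD.
\]
They contribute $O(D^{-1/2})$ by \eqref{eq:trivial}. With \eqref{eq:DH}, this proves \eqref{eq:f2}.
\end{proof}

\subsection{Short intervals}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every $n$ occurring in \eqref{eq:V} has $w(n/X)=1$. Insert this weight, extend the integral to all real $x$, and apply Plancherel's theorem:
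\[
 V_f(X,H,\alpha)^2\le\frac1X\int_\R|F_f(\alpha+\theta)|^2\Big(\frac{\sin\pi H\theta}{\pi\theta}\Big)^2d\theta
 \ll H^2\sum_{K\text{ dyadic}}\frac{I_{H/K}(f)^2}{K^2}.
\]
For $K>H$, periodicity and Parseval's identity give $I_{H/K}(f)^2\ll K/H$. These terms contribute $O(1)$, which is $O(H^2/D)$.

For $K\le H$, apply Proposition~\ref{prop:arc} with $H/K$ in place of $H$. By \eqref{eq:D},
\[
 D/K\le D(\alpha,H/K)\le D.
\]
Replacing $H$ by $H/K$ therefore multiplies the right side of \eqref{eq:arc-log} or \eqref{eq:arc-sharp} by at most $\sqrt K$. Since $\sum_K1/K=2$, both \eqref{eq:main-log} and \eqref{eq:main-sharp} follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:R}]
If $k\ge q/2$, then $k\ge R/2$. If $1\le k<q/2$, then $\|k\alpha\|\ge1/q-k/q^2\ge1/(2q)$, so $H\|k\alpha\|\ge R/2$. Thus $D(\alpha,H)\ge R/2$, and the first bound follows from \eqref{eq:main-log}. Under either additional hypothesis, $H^{3/4+\eps'}\le H/L+H/\sqrt R$ for some $\eps'>0$ depending only on $\eps$. The second bound then follows from \eqref{eq:main-sharp}.
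\end{proof}

\subsection{Correlations with an arbitrary sequence}

The inequality \eqref{eq:MV} controls the minor arcs in ternary additive problems. Proposition~\ref{prop:arc} does the same for binary problems, averaged over any number $H$ of shifts.

\begin{corollary}\label{cor:binary}
Let $f\in\MM$, $X\ge3$, $1\le H\le X$ and $R\ge2$. Let $b(n)$ be complex numbers with $\sum_{X<n\le2X}|b(n)|^2\le X$. Put $G(\theta)=\sum_{X<n\le2X}b(n)\e(-n\theta)$ and $\mathfrak M=\{\theta\in[0,1):D(\theta,H)\le R\}$. Then
\[
 \frac1H\sum_{1\le h\le H}\bigg|\sum_{X<n\le2X}b(n)f(n+h)-\int_{\mathfrak M}F_f(\theta)G(\theta)\e(-h\theta)\,d\theta\bigg|^2
 \ll X^2\Big(\frac1{L^2}+\frac{(\log R)^3}R\Big).
\]
\end{corollary}

\begin{proof}
We use a standard argument; compare \cite[Section~3]{MRT2}. The difference inside the absolute value is $\int_{\mathfrak m}F_f(\theta)G(\theta)\e(-h\theta)\,d\theta$, where $\mathfrak m=[0,1)\setminus\mathfrak M$. Insert the weight $(\sin(\pi h/2H)/(\pi h/2H))^2$, which is $\gg1$ for $|h|\le H$, and sum over all $h\in\Z$. By Poisson summation the left side is
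\[
 \ll\iint_{\substack{\theta,\theta'\in\mathfrak m\\ \|\theta-\theta'\|\le1/H}}
 |F_f(\theta)G(\theta)F_f(\theta')G(\theta')|\,d\theta\,d\theta'
 \le\int_{\mathfrak m}|G(\theta)|^2\int_{\theta-1/H}^{\theta+1/H}|F_f(\theta')|^2\,d\theta'\,d\theta.
\]
Apply \eqref{eq:arc-log} with $\alpha=\theta$ to the inner integral, and Parseval's identity to $G$.
\end{proof}

\section{The lower bounds}\label{sec:sharpness}

For long sums, the two terms are attained by Dirichlet characters and by functions adapted to $\alpha$ at large primes \cite[Section~7]{MV}. Twists by $n^{it}$ account for the dependence on $\beta$ \cite[Proposition~8.1]{R1}. We use the same functions, and average over $t$ in order to treat every $\alpha$ and $H$ at once.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
For $\delta>0$, let $\mu_\delta$ be the probability measure on $\R$ with density $2\sin^2(\delta t/2)/(\pi\delta t^2)$. Its characteristic function is $\max\{0,1-|s|/\delta\}$. Hence, for finitely supported $c$,
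\begin{equation}\label{eq:gallagher}
 \int_\R\bigg|\sum_nc(n)n^{it}\bigg|^2d\mu_\delta(t)
 =\frac1\delta\int_0^\infty\bigg|\sum_{y<n\le y\exp(\delta)}c(n)\bigg|^2\frac{dy}y.
\end{equation}
If $c$ is supported in $[1,3X]$ and $\delta\le1/(3X)$, this equals $\sum_n|c(n)|^2$. So $V_f(X,H,\alpha)\ge1$ for some function $f(n)=n^{it}$. This proves \eqref{eq:lower} for bounded $H$, and we now assume that $H$, and hence $X$, is large.

\emph{The term $H/L$.} Let $f$ be completely multiplicative, with $f(p)=\e(-p\alpha)$ for $3X/2<p\le2X$ and $f(p)=0$ otherwise. For $X\le x\le2X$, the sum in \eqref{eq:V} counts the primes of $(3X/2,2X]$ that lie in $(x,x+H]$. Each of them is counted for a set of $x$ of measure at least $H/2$. The mean value of the sum is therefore $\gg H/L$, and so is $V_f(X,H,\alpha)$.

\emph{The term $H/\sqrt D$.} If $q\not\equiv2\pmod4$, let $f_0$ be a primitive character modulo $q$. If $q\equiv2\pmod 4$, let $f_0(n)=(-1)^{n-1}\chi(n)$ with $\chi$ primitive modulo $q/2$. In both cases $f_0\in\MM$, and $f_0(n)\e(an/q)$ has period $q$. Its sum over a period has modulus $\sqrt q$ in the first case and $2\sqrt{q/2}$ in the second. Its mean value $\gamma$ thus satisfies $|\gamma|\ge q^{-1/2}$.

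Take $\delta=H/(100BX)$. Let $X\le x\le2X$ and $x\le y\le x+H/2$, and put $U=y(\exp(\delta)-1)$. Then
\[
 \frac H{100B}\le U\le\frac H{30B},
\]
so $(y,y+U]\subseteq(x,x+H]$ and $|\beta|U\le1/30$. Partial summation gives
\[
 \sum_{y<n\le y+U}f_0(n)\e(n\alpha)=\gamma\int_y^{y+U}\e(\beta s)\,ds+O(q).
\]
The main term is $\gg H/(B\sqrt q)$ in modulus. Its ratio to $q$ is $\gg H/D^{3/2}\gg H^{1/4}$, so it dominates the error.

Apply \eqref{eq:gallagher} with $c(n)=f_0(n)\e(n\alpha)\ind_{x<n\le x+H}$, keep only $x\le y\le x+H/2$, and average over $x$. With $f_t(n)=f_0(n)n^{it}$ we obtain
\[
 \int_\R V_{f_t}(X,H,\alpha)^2\,d\mu_\delta(t)\gg\frac1\delta\cdot\frac HX\cdot\frac{H^2}{B^2q}\gg\frac{H^2}D.
\]
Some $f_t\in\MM$ therefore has $V_{f_t}(X,H,\alpha)\gg H/\sqrt D$. This completes the proof of \eqref{eq:lower}.

If $H\ge L^{4+\eps}$ or $D\le H^{1/2-\eps}$, then $H^{3/4+\eps'}\le H/L+H/\sqrt D$ for some $\eps'>0$ depending only on $\eps$. So \eqref{eq:order} follows from \eqref{eq:lower} and \eqref{eq:main-sharp}.
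\end{proof}

\section{Conclusion and future work}\label{sec:conclusion}

The largest root mean square of a short exponential sum with coefficients in $\MM$ has order $H/\log X+H/\sqrt D$, except possibly when both $H<(\log X)^{4+\eps}$ and $D>H^{1/2-\eps}$. In that range our upper and lower bounds differ by a factor $O((\log2H)^{3/2})$, which we have not removed. It comes from the first term of \eqref{eq:block-one}, that is, from the solutions of $mn=m'n'$, after the prime blocks are added by the triangle inequality. Removing it appears to require some orthogonality between different blocks.

A second question is the inverse problem. For long sums, the functions that come close to the extremal order are described in \cite{dBG,GL}. One expects that if $H/\sqrt D$ dominates the other terms of \eqref{eq:main-sharp} and $V_f(X,H,\alpha)\gg H/\sqrt D$, then $f$ pretends to be $\chi(n)n^{it}$ for a character $\chi$ modulo $q$. For bounded $D$ this belongs to the theory of \cite{MR,MRT}. We do not prove a version that is uniform in $D$.

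\end{document}
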